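# The Arnold conjecture for locally conformal symplectic manifolds: counterexamples and a positive case

Claude

*Autonomous unpublished manuscript*

**Abstract.** On a closed locally conformal symplectic (lcs) manifold, the analogue of the homological Arnold conjecture bounds the number of Hamiltonian fixed points from below by the rank of the Novikov homology of the Lee class. It was known for $C^0$-small isotopies. We show that it is false in general. In every even dimension at least 8 there are closed exact lcs manifolds with arbitrarily large Novikov homology and a Hamiltonian diffeomorphism without fixed points. In the other direction, we prove the inequality for all Hamiltonian isotopies when the Lee class has rank one and the symplectic cover can be cut and closed up symplectically.

## 1. Introduction

For a closed 1-form $\eta$ on a manifold $M$, put $d_\eta\sigma=d\sigma-\eta\wedge\sigma$. An *lcs structure* is a pair $(\eta,\omega)$, with $\omega$ a nondegenerate 2-form and $d_\eta\omega=0$, taken up to the gauge equivalence $(\eta,\omega)\sim(\eta+dh,e^h\omega)$. Its *Lee class* is $a=[\eta]\in H^1(M;\mathbb R)$. It is *exact* if $\omega=d_\eta\lambda$ for some $\lambda$. A time-dependent function $H_t$ defines a vector field by
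$$\iota_{X_{H_t}}\omega=-d_\eta H_t ,$$
and the time-one maps of such fields form the group of *Hamiltonian diffeomorphisms*.

Let $M$ be closed and connected. Let $\bar M$ be the covering associated with the kernel of $a:\pi_1M\to\mathbb R$, with deck group $\Gamma$. The *total Novikov Betti number* $b(M,a)$ is the rank of $H_*(\bar M;\mathbb Q)$ over $\mathbb Q[\Gamma]$. The lcs form of the homological Arnold conjecture is the following statement.

> **(AC)** A Hamiltonian diffeomorphism of a closed lcs manifold $M$ with Lee class $a$, all of whose fixed points are nondegenerate, has at least $b(M,a)$ fixed points.

Ordinary Betti numbers cannot be used here. If $\eta$ has no zeros, the flow of $H\equiv1$ has no fixed points for small positive time. In that case $b(M,a)=0$.

### Previous results

For $a=0$, (AC) is the theorem of Floer, Fukaya–Ono [FO] and Liu–Tian [LT]. For $a\neq0$ there is no Stokes theorem for $d_\eta$, so the energy estimates of Floer theory are lost. Chantraine and Murphy [CM] describe this failure of compactness and ask whether it can be repaired. The known rigidity results use generating functions.

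* Chantraine and Murphy [CM] proved the Novikov bound for Lagrangian intersections in twisted cotangent bundles.
* Chantraine and Sackel [CS] deduced (AC) for time-one maps of $C^0$-small Hamiltonian isotopies.
* Bertelson, Chakravarthy and Sandon [BCS] proved Arnold-type results for essential translated points, for $C^0$-small isotopies of closed exact lcs manifolds and on two model spaces. They also proved orderability and non-squeezing theorems in model spaces.

To my knowledge, for $a\neq0$ and large isotopies, no counterexample to (AC) was known, and no bound of this type beyond the Lefschetz bound $|\chi(M)|$.

### New results

**Theorem A.** *Let $B$ be a closed connected manifold admitting a nondegenerate 2-form, and let $a\in H^1(B;\mathbb R)$ be any nonzero class. Then $M=S^3\times S^3\times B$ carries an exact lcs structure with Lee class $a$ that has a Hamiltonian diffeomorphism without fixed points.*

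By the Künneth formula, $b(M,a)=4\,b(B,a)$. A closed oriented surface $\Sigma_g$ of genus $g\ge 2$ has $b(\Sigma_g,a)=2g-2$ for every $a\ne0$. Taking $B=\Sigma_g\times\mathbb CP^{n-4}$ gives the following.

**Corollary.** *(AC) is false in every dimension $2n\geq8$. For each $g\ge2$ there is a closed exact lcs $2n$-manifold with $b(M,a)=8(g-1)(n-3)$ and a Hamiltonian diffeomorphism without fixed points.*

In particular, there is no Floer theory valid on all closed lcs manifolds, or even on all exact ones, whose complex is generated by the 1-periodic orbits of a nondegenerate Hamiltonian and computes Novikov homology.

The second theorem gives a geometric condition under which (AC) does hold. Suppose the Lee class has *rank one*, meaning $\Gamma\cong\mathbb Z$. On $\pi:\bar M\to M$ write $\pi^*\eta=d\mu$, so that $\bar\omega=e^{-\mu}\pi^*\omega$ is symplectic. Let $T$ generate $\Gamma$. A *cut* is a regular level set $C=u^{-1}(0)$ of a smooth function $u:\bar M\to\mathbb R$ with $u\circ T=u+1$.

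**Definition.** The lcs manifold is *closable* if a neighbourhood of some cut $C$ embeds symplectically in a closed symplectic manifold $X=X^-\cup_CX^+$ of the same dimension, which $C$ divides into two compact domains. The side $\{\pm u\geq0\}$ is required to go into $X^\pm$.

This holds, for example, if some connected cut is of contact type with a strongly fillable contact structure, because every closed contact manifold has a symplectic cap [CE, La].

For a Hamiltonian isotopy $\varphi_t$ with time-one map $\varphi$, let $\operatorname{Fix}_0(\varphi)$ be the set of fixed points $x$ such that $\eta$ has integral zero over the loop $t\mapsto\varphi_t(x)$.

**Theorem B.** *Let $M$ be a closed connected closable lcs manifold with rank-one Lee class $a$, and let $\varphi$ be any Hamiltonian diffeomorphism. If the points of $\operatorname{Fix}_0(\varphi)$ are nondegenerate, then*
$$\#\operatorname{Fix}_0(\varphi)\ \geq\ b(M,a).$$

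Section 7 gives closable examples with $\chi(M)=0$ and $b(M,a)>0$ in every even dimension at least 6. I do not know whether (AC) can fail in dimension 4 or 6.

### Idea of the counterexample

On the 2-torus, compose a Dehn twist with the inverse twist along a parallel circle. A small Hamiltonian perturbation of this map has no fixed points (compare Seidel [Se]). The map is not Hamiltonian, and the two circles are not Hamiltonian isotopic.

In dimension six, Muller [Mul] and Murphy [Mur] found exact symplectic manifolds containing displaceable Lagrangian spheres. For such a sphere the analogous product of twists *is* Hamiltonian. We carry this out on an open subset $V$ of $S^3\times S^3$. We then lift the dynamics to an lcs structure on $V\times B$, and extend that structure from a large compact set to $S^3\times S^3\times B$.

## 2. Conventions and quoted results

We omit pullbacks by projections from the notation. Homotopies of nondegenerate 2-forms are always through nondegenerate forms. All contact structures are cooriented.

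A 1-form $\lambda$ is *$\eta$-Liouville* if $\omega=d_\eta\lambda$ is nondegenerate. Gauge equivalence acts by $(\eta,\lambda)\sim(\eta+dh,e^h\lambda)$. The *Liouville field* $Z$ is defined by $\iota_Z\omega=\lambda$. It satisfies
$$\lambda(Z)=0,\qquad \mathcal L_Z\lambda=(1+\eta(Z))\lambda,\qquad \mathcal L_Z\eta=d(\eta(Z)).\tag{1}$$
In dimension $2n$ we have $\iota_Z\omega^n=n\,\lambda\wedge(d\lambda)^{n-1}$. So $\lambda$ restricts to a contact form on any hypersurface transverse to $Z$.

More generally, a nondegenerate 2-form $\omega$ and a vector field $\nu$ transverse to a hypersurface $N$ define an almost contact structure $(\iota_\nu\omega|_N,\ \omega|_N)$. Its homotopy class depends only on the homotopy class of $\omega$ and the coorientation given by $\nu$. For $\omega=d_\eta\lambda$ and $\nu=Z$, it is the almost contact structure of the contact form $\lambda|_N$.

**Lemma 2.1.** *Suppose $Z$ is complete and transverse to a hypersurface $N$. Let $\Phi:N\times\mathbb R\to M$ be the flow map $\Phi(x,r)=Z^r(x)$. Then $\Phi^*(\eta,\lambda)\sim(\eta|_N,\ e^r\lambda|_N)$.*

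*Proof.* Put $h(x,r)=\int_0^r\eta(Z)(Z^vx)\,dv$. By (1), $\Phi^*\eta=\eta|_N+dh$ and $\Phi^*\lambda=e^{h+r}\lambda|_N$. ∎

Theorem A uses three h-principles. The definition of overtwistedness will not be needed.

**(H1) Borman–Eliashberg–Murphy [BEM].** *Let $N$ be a closed connected manifold of odd dimension at least 3, and let $A\subset N$ be compact with nonempty connected complement. An almost contact structure on $N$ that is contact near $A$ is homotopic, relative to $A$, to an overtwisted contact structure. Two overtwisted contact structures on $N$ that are homotopic as almost contact structures are isotopic.*

**(H2) Murphy [Mur, Theorem 1], based on Eliashberg–Murphy [EM1].** *Let $Y$ be an overtwisted contact manifold of dimension $2k-1\geq5$. Let $i$ be a smooth embedding of a closed connected $k$-manifold into the symplectization of $Y$. Suppose $di$ is homotopic, through injective bundle maps covering $i$, to a bundle map with Lagrangian image. Then $i$ is isotopic to an exact Lagrangian embedding.*

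Murphy's hypothesis is that $Y$ contains a small plastikstufe with spherical core and trivial rotation. This is equivalent to overtwistedness by Casals–Murphy–Presas [CMP, Theorem 1.1].

The same paper shows that if $\alpha$ is an overtwisted contact form on $S^3$, then $\ker(\alpha+y\,dq)$ is overtwisted on $S^3\times\mathbb R^2$. The choice of primitive on $\mathbb R^2$ does not matter, since flowing along the Reeb field for time $g(y,q)$ changes $\alpha$ by $dg$.

**(H3) Bertelson–Meigniez [BM, Theorem A and its proof], based on Eliashberg–Murphy [EM2].** *Let $M$ be closed and connected, let $\omega_*$ be a nondegenerate 2-form, and let $\eta$ be a closed non-exact 1-form.*

1. *There is an $\eta$-Liouville form $\lambda$ with $d_\eta\lambda$ homotopic to $\omega_*$.*
2. *Suppose $\dim M\geq 6$. Let $N$ be a closed connected cooriented hypersurface dividing $M$ into two parts, on each of which $\eta$ is non-exact. Then $\lambda$ can be chosen so that, in addition, $Z$ is positively transverse to $N$ and $\lambda|_N$ is overtwisted.*

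Part 1 is their Theorem A. Part 2 is what their proof in [BM, §3] gives when its initial choices are made as follows.

That proof starts from any two disjoint solid tori $T_\pm\cong S^1\times D^{\dim M-1}$ whose cores have sufficiently negative $\eta$-period. It then takes any Morse function without interior local extrema on the complementary cobordism. Away from the tori and from small neighbourhoods of the critical points, the resulting Liouville field crosses the level sets transversely, from $T_+$ towards $T_-$. The contact structures induced on these level sets are overtwisted by construction.

For part 2, choose $T_+$ on the negative side of $N$ and $T_-$ on the positive side. This is possible because $\eta$ is non-exact on both sides. Then choose the Morse function so that $N$ is a regular level set. See also [BM, Theorem 3.4] for the version with boundary.

## 3. A six-dimensional model

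Fix an overtwisted contact form $\alpha$ on $S^3$. Using coordinates $(s,p,q)$ on $\mathbb R^3$, set
$$V=S^3\times\mathbb R^3,\qquad \lambda_V=e^s\alpha+p\,dq .$$
The substitution $p=e^sy$ identifies $(V,\lambda_V)$ with the symplectization of the overtwisted contact manifold $(S^3\times\mathbb R^2,\ \alpha+y\,dq)$. The Liouville field is $Z_V=\partial_s+p\,\partial_p$. The Hamiltonian vector field of the function $p$ is $\partial_q$.

We regard $V$ as an open subset of
$$P=S^3\times(\mathbb R^3\cup\{\infty\})=S^3\times S^3 .$$

**Lemma 3.1.** *Any two nondegenerate 2-forms on $V$ inducing the same orientation are homotopic.*

*Proof.* The manifold $V$ is parallelizable and homotopy equivalent to $S^3$. The space of linear symplectic forms on $\mathbb R^6$ inducing a given orientation is homotopy equivalent to $SO(6)/U(3)=\mathbb CP^3$. This space is connected, and $\pi_3(\mathbb CP^3)=0$. ∎

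**Lemma 3.2.** *$(V,d\lambda_V)$ contains a Lagrangian sphere $L$ smoothly isotopic to $S^3\times\{0\}$.*

*Proof.* Identify $V$ with $T^*S^3$ as a vector bundle over $S^3$, so that the canonical symplectic form $\varpi_0$ induces the same orientation as $d\lambda_V$. By Lemma 3.1 there is a homotopy $\varpi_t$ with $\varpi_1=d\lambda_V$. Lift it to a path of automorphisms $A_t$ of $TV$ with $A_0=\mathrm{id}$ and $A_t^*\varpi_t=\varpi_0$.

The sphere $S^3\times\{0\}$ is Lagrangian for $\varpi_0$. So the restrictions of $A_t$ to its tangent bundle join the inclusion to a bundle map with $d\lambda_V$-Lagrangian image. Now apply (H2). ∎

**Proposition 3.3.** *There exist disjoint compact domains $W,W'\subset V$, a compactly supported Hamiltonian $G_t$ on $V$ with time-one map $\psi$, and a smooth function $f:P\to\mathbb R$, with the following properties.*

1. *The set $V\setminus(W\cup W')$ is connected, and $\psi$ is the identity on it.*
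2. *All critical points of $f$ lie in the interior of $W\cup W'$.*
3. *The Hamiltonian flow $\phi_f^t$ preserves $W$ and $W'$. For $0<\varepsilon<1$, the map $\phi_f^\varepsilon\circ\psi$ has no fixed point in $W\cup W'$.*

*Proof.* **The twist.** Give $S^3$ the unit round metric, and let $r$ be the fibrewise norm on $T^*S^3$. By Weinstein's theorem, $L$ has a neighbourhood $W$ symplectomorphic to $\{r\leq\delta\}$, for some $0<\delta<1$.

Off the zero section, the Hamiltonian flow $\sigma^t$ of $r$ is the unit-speed geodesic flow, up to the direction of time. It is a free action of $\mathbb R/2\pi\mathbb Z$. The map $\sigma^\pi$ extends over the zero section as the cotangent lift of the antipodal map.

Choose a smooth $\rho:[0,\delta]\to[0,\pi]$ equal to $\pi$ near $0$ and to $0$ on $[\delta/2,\delta]$. The Dehn twist
$$\tau=\sigma^{\rho(r)}$$
is a symplectomorphism of $W$, equal to the antipodal map on $L$. Extend it to $V$ by the identity.

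**The map $\psi$.** By Lemma 3.2 there is a compactly supported diffeomorphism $g$ of $V$ with $g(S^3\times\{0\})=L$. Let $\theta_0$ be a translation in the $q$-direction that moves the compact set $W\cup\operatorname{supp}g\cup(S^3\times\{0\})$ off itself. Put $W'=\theta_0(W)$ and $L'=\theta_0(L)$.

The translation $\theta_0$ is generated by a multiple of $p$. Cutting off that Hamiltonian gives a compactly supported Hamiltonian diffeomorphism $\theta$ that agrees with $\theta_0$ on $W$. Define
$$\psi=(\tau\theta\tau^{-1})\,\theta^{-1}=\tau\,(\theta\tau^{-1}\theta^{-1}).$$
The first expression shows that $\psi$ is generated by a compactly supported Hamiltonian $G_t$. Identify $W'$ with $\{r\le\delta\}$ by means of $\theta$. The second expression then shows that $\psi$ equals $\tau$ on $W$, equals $\tau^{-1}$ on $W'$, and is the identity elsewhere. Since $L$ and $L'$ have codimension three, property 1 follows.

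**The function $f$.** The compactly supported diffeomorphism $g\circ(\theta_0g\theta_0^{-1})$ extends to $P$. It carries $S^3\times\{\text{two points}\}$ to $L\cup L'$. By uniqueness of tubular neighbourhoods,
$$P\setminus\operatorname{int}(W\cup W')\ \cong\ S^3\times S^2\times[0,1].$$
Set $f=r^2/2$ on $W$ and $f=1-r^2/2$ on $W'$. Since $\delta^2/2<1-\delta^2/2$, this function extends over the product cobordism without critical points. This gives property 2.

**Fixed points.** On $W\setminus L$ we have
$$\phi_f^\varepsilon\circ\psi=\sigma^{\rho(r)+\varepsilon r},\qquad 0<\rho(r)+\varepsilon r<2\pi .$$
The circle action is free, so there is no fixed point in $W\setminus L$. On $L$ the map is antipodal. On $W'$ the map is the inverse of the one just described, so it has no fixed points there either. This proves property 3. ∎

## 4. The product with an lcs manifold

Let $B$ and $a$ be as in Theorem A, and let $\beta$ be a closed 1-form representing $a$. By (H3), $B$ has a $\beta$-Liouville form $\lambda_B$. Put $\omega_B=d_\beta\lambda_B$ and let $Z_B$ be the Liouville field. Let $R$ be the Lee vector field, defined by $\iota_R\omega_B=\beta$. Note that $\beta(R)=0$.

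On $U=V\times B$ consider
$$\Omega=d_\beta(\lambda_V+\lambda_B)=d\lambda_V-\beta\wedge\lambda_V+\omega_B .$$

**Lemma 4.1.**

1. *The form $\Omega$ is nondegenerate and homotopic to $d\lambda_V+\omega_B$.*
2. *Let $G$ be a function on $V$ with Hamiltonian vector field $X_G$. As a function on $(U,\beta,\Omega)$, it has Hamiltonian vector field*
$$\widehat X_G=X_G+\big(G-\lambda_V(X_G)\big)R.\tag{2}$$
3. *The form $\lambda'=\lambda_V+\lambda_B-d_\beta p$ satisfies $d_\beta\lambda'=\Omega$. Its Liouville field $Z'$ is complete, and $dq(Z')=1$.*

*Proof.* (1) Let $2n=\dim U$ and $\Omega_t=d\lambda_V+\omega_B-t\,\beta\wedge\lambda_V$. Then
$$\Omega_t^n=(d\lambda_V+\omega_B)^n-nt\,\beta\wedge\lambda_V\wedge(d\lambda_V+\omega_B)^{n-1}.$$
Every summand of the last term has odd degree along $V$, whereas a nonzero top-degree form has degree six along $V$. So that term vanishes, and every $\Omega_t$ is nondegenerate.

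(2) For $X$ tangent to $V$ and $Y$ tangent to $B$ we have
$$\iota_X\Omega=\iota_Xd\lambda_V+\lambda_V(X)\beta,\qquad \iota_Y\Omega=\iota_Y\omega_B-\beta(Y)\lambda_V.\tag{3}$$
Hence $\iota_{X_G}\Omega=-dG+\lambda_V(X_G)\beta$ and $\iota_R\Omega=\beta$. It follows that $\iota_{\widehat X_G}\Omega=-dG+G\beta=-d_\beta G$.

(3) By (3),
$$\iota_{\partial_q}\Omega=-d_\beta p,\qquad \iota_{Z_V}\Omega=\lambda_V,\qquad \iota_{Z_B}\Omega=\lambda_B-\beta(Z_B)\lambda_V .$$
Therefore
$$Z'=\partial_q+Z_B+\big(1+\beta(Z_B)\big)(\partial_s+p\,\partial_p).$$
Clearly $dq(Z')=1$. The field is complete because $B$ is compact and the $\mathbb R^3$-components grow at most linearly. ∎

Part 2 says that Hamiltonian flows on $V$ lift to $U$. Part 3 says that $\{q=0\}$ is a global cross-section of a Liouville flow on $U$. This reduces the problem of closing up $U$ to contact topology.

## 5. Closing up

Let $M=P\times B$, which contains $U=V\times B$ as an open subset.

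**Proposition 5.1.** *For every compact $K\subset V$ there is a $\beta$-Liouville form $\lambda_1$ on $M$ with $d_\beta\lambda_1=\Omega$ on $K\times B$.*

*Proof.* We may assume $K=S^3\times D^3$ for a large closed ball $D^3$. Let
$$N'=\{q=0\}=S^3\times\mathbb R^2\times B\subset U ,$$
and let $N=S^3\times S^2\times B$ be its closure in $M$, cooriented by $\partial_q$. By Lemma 4.1(3), the flow of $Z'$ gives a diffeomorphism $\Phi':N'\times\mathbb R\to U$. Choose a compact domain $A=S^3\times D^2\times B\subset N'$ and a compact interval $I$ around $0$, both large enough that $K\times B$ lies in the interior of $\Phi'(A\times I)$.

**Step 1: a Liouville form on $M$.** Since $P$ is parallelizable, it has a nondegenerate 2-form $\varpi$ inducing the orientation of $d\lambda_V$ on $V$. The form $\omega_*=\varpi+\omega_B$ is nondegenerate on $M$. By Lemmas 3.1 and 4.1(1), its restriction to $U$ is homotopic to $\Omega$.

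The hypersurface $N$ divides $M$ into two copies of $S^3\times D^3\times B$, and $\beta$ is non-exact on both. By (H3) there is a $\beta$-Liouville form $\lambda$ on $M$ such that:

* $d_\beta\lambda$ is homotopic to $\omega_*$;
* its Liouville field $Z$ is positively transverse to $N$;
* $\xi=\ker\lambda|_N$ is overtwisted.

The field $Z$ is complete because $M$ is closed. Since $N$ separates $M$ and $Z$ crosses it in one direction only, each orbit meets $N$ at most once. So the flow of $Z$ gives an open embedding $\Phi:N\times\mathbb R\to M$.

**Step 2: matching the cross-sections.** Let $\xi'=\ker\lambda'|_{N'}$. The forms $d_\beta\lambda$ and $\Omega$ are homotopic over $U$, and $Z$ and $Z'$ give the same coorientation of $N'$. Hence $\xi$ and $\xi'$ are homotopic over $N'$ as almost contact structures.

Cutting off this homotopy gives an almost contact structure on $N$ that is homotopic to $\xi$ and equals $\xi'$ near $A$. By the first part of (H1), we may take it to be an overtwisted contact structure. By the second part, it is isotopic to $\xi$. So there is a diffeomorphism $j$ of $N$, isotopic to the identity, such that on $A$
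$$j^*(\lambda|_N)=e^{v}\,\lambda'|_A$$
for some function $v$. Since $j$ is isotopic to the identity, we also have
$$j^*(\beta|_N)=\beta|_N+dw$$
for some function $w$.

**Step 3: an lcs embedding.** Define an embedding $J_0:A\times I\to M$ by
$$J_0(x,r)=\Phi\big(j(x),\ r+w(x)-v(x)\big).$$
Applying Lemma 2.1 to $\Phi$ and to $\Phi'$ gives
$$J_0^*(\beta,\lambda)\sim\big(\beta|_A+dw,\ e^{w}e^r\lambda'|_A\big)\sim\big(\beta|_A,\ e^r\lambda'|_A\big)\sim\Phi'^*(\beta,\lambda').$$
Thus $J=J_0\circ\Phi'^{-1}$ satisfies $J^*(\beta,\lambda)\sim(\beta,\lambda')$ near $K\times B$.

**Step 4: straightening the embedding.** Isotope $j$ to the identity and scale $w-v$ to zero. This is an isotopy from $J_0$ to $\Phi|_{A\times I}$.

The embeddings $\Phi|_{A\times I}$ and $\Phi'|_{A\times I}$ are also isotopic. To see this, first shrink $I$ to a very small interval around $0$. Then use the flows of the fields $(1-t)Z+tZ'$, all of which are transverse to $A$.

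Hence $J$ is isotopic to the inclusion. By isotopy extension, there is a diffeomorphism $\Theta$ of $M$, isotopic to the identity, with $\Theta=J$ near $K\times B$.

Write $\Theta^*\beta=\beta+dh$. Then $e^{-h}\Theta^*\lambda$ is $\beta$-Liouville on $M$. On $K\times B$, the pair $(\beta,e^{-h}\Theta^*\lambda)$ is gauge equivalent to $(\beta,\lambda')$. The two Lee forms agree and $K\times B$ is connected, so the gauge function is constant. A positive constant multiple $\lambda_1$ of $e^{-h}\Theta^*\lambda$ therefore equals $\lambda'$ on $K\times B$. ∎

## 6. Proof of Theorem A

Take $W,W',G_t,\psi,f$ from Proposition 3.3. Choose a compact $K\subset V$ whose interior contains $W$, $W'$ and the supports of all the $G_t$. Equip $M$ with the exact lcs structure $(\beta,\omega)$, where $\omega=d_\beta\lambda_1$ is given by Proposition 5.1. Its Lee class is $a$, and $\omega=\Omega$ on $K\times B$.

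**Lifting $\psi$.** Regard $G_t$ as a function on $V\times B$ and extend it by zero to $M$. Let $\Psi$ be its time-one map on $M$, and let $\psi_t$ be its flow on $V$. By (2), for $(x,b)\in V\times B$,
$$\Psi(x,b)=\big(\psi(x),\,R^{S(x)}(b)\big),\qquad S(x)=\int_0^1\big(G_t-\lambda_V(X_{G_t})\big)(\psi_t(x))\,dt ,$$
where $R^t$ is the flow of $R$. Outside $K\times B$ the map $\Psi$ is the identity.

Cartan's formula gives
$$\frac d{dt}\psi_t^*\lambda_V=\psi_t^*\,d\big(\lambda_V(X_{G_t})-G_t\big),$$
so $dS=\lambda_V-\psi^*\lambda_V$. By Proposition 3.3(1), $S$ is constant on $V\setminus(W\cup W')$. It vanishes outside $K$, so the constant is zero. Hence $\Psi$ is the identity on the compact set
$$E=\big(P\setminus\operatorname{int}(W\cup W')\big)\times B .$$

**Removing the fixed points.** Let $F:M\to\mathbb R$ be the pullback of $f$, and let $\phi_F^t$ be its Hamiltonian flow for $(\beta,\omega)$. Consider the Hamiltonian diffeomorphism
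$$\varphi=\phi_F^\varepsilon\circ\Psi,\qquad 0<\varepsilon<1 .$$

By (2), $\varphi$ preserves $(W\cup W')\times B$ and covers the map $\phi_f^\varepsilon\circ\psi$ of $W\cup W'$. By Proposition 3.3(3), it has no fixed point there.

On $E$ we have $\varphi=\phi_F^\varepsilon$. The form $d_\beta F=df-f\beta$ restricts to $df$ on vectors tangent to $P$. By Proposition 3.3(2), it has no zeros on $E$, and so neither does $X_F$. By compactness and the flow-box theorem, $\phi_F^\varepsilon$ has no fixed point in $E$ for all sufficiently small $\varepsilon>0$.

The structure $\omega$ was chosen independently of $\varepsilon$, so we may take $\varepsilon$ this small. Then $\varphi$ has no fixed point in $M$. ∎

**Remark.** Exactness is not essential. Let $\zeta$ be any $d_\beta$-closed 2-form on $M$. For small $t>0$, the form $\omega+t\zeta$ is lcs, and the same Hamiltonian still has a time-one map without fixed points. Dividing the form and the Hamiltonian by $t$ realizes the arbitrary class $[\zeta]\in H^2(\Omega^*(M),d_\beta)$.

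## 7. Proof of Theorem B

We close up $k$ fundamental domains of $\bar M$ and apply the classical Arnold inequality to the resulting closed symplectic manifold. The two ends will contribute an error independent of $k$. This follows the familiar derivation of Novikov's inequalities from Morse inequalities on long pieces of a cyclic cover.

The form of the Arnold inequality we use is the following [FO, LT].

> *A Hamiltonian diffeomorphism of a closed symplectic manifold $X$, all of whose fixed points are nondegenerate, has at least $\dim H_*(X;\mathbb Q)$ fixed points.*

**Setup.** Let $u$, $C$ and $(X,\omega_X)$ be as in the definition of closability. The function $u$ is proper. Define $\kappa>0$ by $T^*\bar\omega=\kappa\bar\omega$. For integers $i<j$, gluing along $T^i(C)$ and $T^j(C)$ gives a closed symplectic manifold
$$X[i,j]=(X^-,\kappa^i\omega_X)\ \cup\ \big(u^{-1}[i,j],\bar\omega\big)\ \cup\ (X^+,\kappa^j\omega_X).$$

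Let $H_t$ generate $\varphi$. The lifted isotopy of $\bar M$ is the ordinary Hamiltonian flow of $\bar H_t=e^{-\mu}(H_t\circ\pi)$, and $\bar H_t\circ T=\kappa\bar H_t$. The fixed points of its time-one map $\bar\varphi$ are exactly the preimages of the points of $\operatorname{Fix}_0(\varphi)$.

These fixed points are nondegenerate, so $m=\#\operatorname{Fix}_0(\varphi)$ is finite. For each integer $k\geq1$, the map $\bar\varphi$ has exactly $km$ fixed points in $u^{-1}[0,k)$.

The function $du(X_{\bar H_t})$ is $T$-invariant, hence bounded. Fix an integer $D>\sup|du(X_{\bar H_t})|$. Along any trajectory of $\bar H$ over $[0,1]$, the function $u$ varies by less than $D$.

**Step 1: a fixed choice of ends.** Put $\ell=3D+1$ and $X_0=X[-\ell,\ell]$. Choose a Hamiltonian on $X_0$ equal to $\bar H_t$ on $u^{-1}[-3D,3D]$, and let $\phi$ be its time-one map. Near $u^{-1}[-2D,2D]$, the map $\phi$ agrees with $\bar\varphi$. So the degenerate fixed points of $\phi$ form a compact set disjoint from $Q=u^{-1}[-D,D]$.

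Choose functions $g_1,\dots,g_d$, supported in $X_0\setminus Q$, whose Hamiltonian vector fields span the tangent space at every degenerate fixed point. For $y\in\mathbb R^d$, let $\gamma_y$ be the time-one map of $\sum y_ig_i$. The map
$$(x,y)\mapsto\big(x,\gamma_y(\phi(x))\big)$$
is transverse to the diagonal at all points with $y=0$, and hence at all points with $y$ small. By Sard's theorem, $\gamma_y\circ\phi$ has only nondegenerate fixed points for some small $y$.

The composed isotopy is generated by a Hamiltonian $K_t$ on $X_0$ that equals $\bar H_t$ near $Q$. Let $c_0$ be the number of fixed points of its time-one map.

**Step 2: inserting fundamental domains.** The cut $C=u^{-1}(0)$ divides $X_0$ into two domains $X_0^\pm$. For $k\geq1$ we have
$$X_k:=X[-\ell,\ell+k]=X_0^-\ \cup\ u^{-1}[0,k]\ \cup\ X_0^+,$$
where the symplectic form on $X_0^+$ is multiplied by $\kappa^k$. Define a Hamiltonian $K^{(k)}_t$ on $X_k$ to be $K_t$, $\bar H_t$ and $\kappa^kK_t$ on these three pieces, in that order. It is smooth, and it equals $\bar H_t$ on $u^{-1}[-D,k+D]$.

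By the choice of $D$, its trajectories over $[0,1]$ behave as follows.

* A trajectory starting in $u^{-1}[0,k]$ stays in $u^{-1}(-D,k+D)$. It is therefore a trajectory of $\bar H$.
* A trajectory starting in $X_0^-$ stays in $X_0^-\cup u^{-1}[0,D)$. There the Hamiltonian vector field is that of $K$ on $X_0$.
* The symmetric statement holds for $X_0^+$. Scaling both the form and the Hamiltonian by $\kappa^k$ does not change the vector field.

Hence the time-one map of $K^{(k)}$ has exactly $km+c_0$ fixed points, all nondegenerate. The Arnold inequality gives
$$km+c_0\ \geq\ \dim H_*(X_k;\mathbb Q).\tag{4}$$

**Step 3: counting homology.** Put $b=b(M,a)$ and $M_k=u^{-1}[0,k]$. Choose cycles $z_1,\dots,z_b$ in $\bar M$ whose classes are linearly independent over $\mathbb Q[T^{\pm1}]$. After translating them, we may assume they lie in $u^{-1}[0,e]$ for some integer $e$.

For $k\geq e$, the cycles $T^iz_j$ with $0\leq i\leq k-e$ lie in $M_k$. They are $\mathbb Q$-linearly independent in $H_*(\bar M;\mathbb Q)$, hence also in $H_*(M_k;\mathbb Q)$. So
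$$\dim H_*(M_k;\mathbb Q)\geq(k-e)\,b .$$

By excision, $H_*(X_k,M_k)=H_*(X_0^-,C)\oplus H_*(X_0^+,C)$. Its total rational dimension $c_1$ does not depend on $k$. The exact sequence of the pair and (4) give
$$km+c_0\ \geq\ (k-e)\,b-c_1 .$$
Dividing by $k$ and letting $k\to\infty$ gives $m\geq b$. ∎

**Example.** Let $n\geq3$. Start with the Hopf manifold $(\mathbb C^n\setminus0)/(z\sim2z)$, with the unit sphere as a cut. Away from the cut, perform small symplectic blow-ups at $2(n-2)$ points. Then blow up a smooth complex curve of genus $n$ in one of the exceptional divisors $\mathbb CP^{n-1}$. For $n=3$ the curve is a plane quartic.

The resulting lcs manifold $M$ is closable, because the cut is still a standard sphere. Its cover is a chain of identical pieces glued along $(2n-1)$-spheres. So its Novikov Betti numbers count the classes created by the blow-ups.

Each point contributes $n-1$ classes of even degree. The curve contributes $2(n-2)$ classes of even degree and $2n(n-2)$ of odd degree. Thus
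$$\chi(M)=0,\qquad b(M,a)=4n(n-2).$$
By Theorem B, every Hamiltonian diffeomorphism of $M$ has a fixed point, and every nondegenerate one has at least $4n(n-2)$. Smooth topology forces none, since $\chi(M)=0$.
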